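\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\let\leq\leqslant
\let\geq\geqslant

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\e}{{\rm e}}
\newcommand{\ii}{{\rm i}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lra}{\leftrightarrow}
\DeclareMathOperator{\im}{Im}

\title{\bfseries The critical point of the planar\\ random-cluster model for $0<q<1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that for every cluster-weight $0<q<1$, the random-cluster model on the square lattice has a sharp phase transition at the self-dual point $\sqrt q/(1+\sqrt q)$. Below this point, connection probabilities decay exponentially, uniformly in the boundary conditions. Above it, there is a unique infinite cluster. Together with the theorem of Beffara and Duminil-Copin for $q\geq1$, this determines the critical point for all $q>0$. The proof uses neither positive association nor monotonicity in $p$; it is based on the zeros of a deformed partition function. It also covers the triangular and hexagonal lattices, and every doubly periodic isoradial graph.
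\end{abstract}

\section*{Introduction}

The random-cluster model of Fortuin and Kasteleyn~\cite{FK} brings percolation, the Potts models and spanning trees into a single family. On a finite graph with edge set $E$, it selects a set $\omega\subset E$ of open edges with probability proportional to
\[ p^{|\omega|}(1-p)^{|E\setminus\omega|}q^{k(\omega)}, \]
where $k(\omega)$ is the number of clusters, $p\in(0,1)$ and $q>0$. When $q\geq1$ the measure is positively associated, and most of the theory rests on this fact. When $q<1$ positive association fails. The usual comparisons between values of $p$ and between boundary conditions are lost with it, so that even the existence of a critical point requires a proof.

On the square lattice, planar duality maps the model to itself with a different edge-weight. The only fixed point of this map is
\[ p_{sd}(q)=\frac{\sqrt q}{1+\sqrt q}, \]
and the phase transition is conjectured to take place there for every $q>0$. Beffara and Duminil-Copin~\cite{BDC} proved this for $q\geq1$ and left the range $q<1$ as an open problem.

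\bigskip

We prove the conjecture in the whole remaining range. The class of infinite-volume measures is defined in Section~\ref{sec:basic}. It contains all Gibbs measures, and all subsequential limits of finite-volume measures with free, wired or other planar boundary conditions.

\begin{theorem}\label{thm:critical}
Let $0<q<1$ and $p\neq p_{sd}(q)$. There is a unique infinite-volume random-cluster measure on $\Z^2$ with parameters $(p,q)$. Almost surely, it has no infinite cluster if $p<p_{sd}(q)$, and exactly one if $p>p_{sd}(q)$. Thus the critical point exists, and
\[ p_c(q)=\frac{\sqrt q}{1+\sqrt q}. \]
\end{theorem}

For $q<1$, comparison with Bernoulli percolation shows that the model is sub-critical when $p<q/(1+q)$ and super-critical when $p>1/2$, see~\cite{Grimmett}. Beffara, Faipeur and Oke~\cite{BFO} enlarged both regions, without reaching $p_{sd}$. Klausen and Kravitz~\cite{KK} proved that primal and dual infinite clusters cannot coexist in a half-plane, as evidence for the bound $p_c\geq p_{sd}$. At the self-dual point itself, Glazman and Lammers~\cite{GL} constructed a Gibbs measure with neither primal nor dual percolation, and a recent preprint of OpenAI~\cite{OpenAI} proves the convergence of interfaces to SLE. These works do not determine the phase of the model for $p$ close to, but different from, $p_{sd}$.

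Theorem~\ref{thm:critical} will follow from duality and the next statement, which says that the transition is sharp. We write $\phi_n^\xi$ for the measure on $\Lambda_n=[-n,n]^2\cap\Z^2$ with boundary condition $\xi$.

\begin{theorem}\label{thm:decay}
Let $0<q<1$ and $p<p_{sd}(q)$. There exist $C,c\in(0,\infty)$ such that, for every $n\geq1$ and every boundary condition $\xi$,
\[ \phi^\xi_n(0\lra\partial\Lambda_n)\leq C\e^{-cn}. \]
\end{theorem}

\bigskip

The argument has three parts. The first is a circle theorem. In the loop representation, each loop has weight $\sqrt q=2\cos\lambda$. We replace the weight of a loop of length $|\ell|$ by $2\cos(t|\ell|\mp\lambda)$, with a sign given by its orientation, and show that the resulting partition function has only real zeros in $t$. When $p<p_{sd}$, a symmetry of the associated six-vertex model~\cite{BKW} then shows that, with free boundary conditions, there is no zero in an interval $[0,\delta]$ independent of the volume.

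The idea of locating the Potts critical point through a circle theorem for the six-vertex model is due to Hintermann, Kunz and Wu~\cite{HKW}, who treated $q\geq4$. For $q>4$ and $p\neq p_{sd}$, the physical parameter lies off the curve that carries the zeros. For $q<4$ it lies on that curve: it is the point $t=0$, at the very end of the zero-free interval.

The second part, which is the heart of the paper, shows that the zero-free interval extends past $t=0$. In a box of size $n$ there are of order $n^2$ zeros, and their moments are determined by local data. Since zeros come in whole numbers, this forces the zero closest to the origin to be at distance much larger than $n^{-2}$. The reasoning is related to Bernstein's lower bound for quadratures with equal weights (see~\cite{GP}). Because one side of the origin is already free of zeros, $n^{-2}$ is also the threshold for a finite-size criterion, and we obtain a gap that is uniform in $n$. Exponential decay with free boundary conditions follows.

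The third part passes from free to arbitrary boundary conditions. It uses a representation of connection probabilities as hitting probabilities, valid for $q<1$, which appears in~\cite{OpenAI}. We include a short proof of it.

\bigskip

Self-duality and the reflection symmetries of $\Z^2$ are not essential to the argument, which applies to all doubly periodic isoradial graphs (Theorem~\ref{thm:isoradial}). In particular, the formulas proved in~\cite{BDC} for $q\geq1$ on two other lattices remain true.

\begin{theorem}\label{thm:triangular}
Let $0<q<1$. Theorems~\ref{thm:critical} and~\ref{thm:decay} hold on the triangular and hexagonal lattices, with $p_{sd}$ replaced by $p_c=y_c/(1+y_c)$, where $y_c$ is the positive root of
\[ y^3+3y^2=q\quad\text{(triangular)},\qquad y^3-3qy=q^2\quad\text{(hexagonal)}. \]
\end{theorem}

\bigskip

Several questions are left aside. We make no statement at $p=p_{sd}$, and we do not determine the rate at which the correlation length grows near that point. We also do not show that connection probabilities increase with $p$. Finally, the counting argument is specific to two dimensions and the zero-free interval comes from the isoradial structure, so other lattices will need other ideas.

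\bigskip

Section~\ref{sec:basic} sets up the model and its loops. Section~\ref{sec:circle} proves the circle theorem and the existence of the interval $[0,\delta]$, and Section~\ref{sec:gap} extends this interval past the origin. Theorems~\ref{thm:critical} and~\ref{thm:decay} are proved in Section~\ref{sec:proofs}, and other lattices are treated in Section~\ref{sec:isoradial}.

\section{The model and its loop representation}\label{sec:basic}

The facts collected here hold for all $q>0$; see~\cite{Grimmett} for background.

\paragraph{Finite graphs and boundary conditions.}
Let $G=(V,E)$ be a finite graph, possibly with multiple edges, and let $p_e\in(0,1)$ for $e\in E$. The random-cluster measure $\phi_G$ gives to $\omega\subset E$ a probability proportional to
\[ q^{k(\omega)}\prod_{e\in\omega}p_e\prod_{e\notin\omega}(1-p_e), \]
where $k(\omega)$ is the number of connected components of $(V,\omega)$. Unless otherwise stated, $p_e=p$ for all $e$. For $A\subset V$, we write $\phi_G^A$ for the measure on the graph in which $A$ is merged into one vertex. Thus $\phi_G^A=\phi_G$ when $|A|\leq1$.

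A set of vertices of $\Z^2$ is identified with the subgraph it induces. Let $\partial\Lambda_n=\Lambda_n\setminus\Lambda_{n-1}$. A \emph{boundary condition} is a partition $\xi$ of $\partial\Lambda_n$, and $\phi_n^\xi$ is the measure on the graph $\Lambda_n/\xi$ in which each block is merged. The free measure $\phi_n^0$ corresponds to the partition into singletons, and the wired measure $\phi_n^1$ to the partition with one block.

\paragraph{Conditioning.}
Conditioning an edge to be open or closed amounts to contracting or deleting it. Consequently, a measure on a larger region restricts to $\Lambda_n$ as a convex combination of the $\phi_n^\xi$ (the \emph{domain Markov property}). Given all other edges, $e=uv$ is open with probability $p_e$ if $u$ and $v$ are connected without it, and with probability $p_e/(p_e+q(1-p_e))$ otherwise. This gives the \emph{finite energy} property and, after averaging, the identity
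\begin{equation}\label{eq:edge}
\phi_G(e\text{ is open})=p_e+p_e(q^{-1}-1)\,\phi_G(u\not\lra v).
\end{equation}

\paragraph{Planar duality.}
If $G$ is a plane graph, declare a dual edge open when the edge it crosses is closed. The dual configuration follows the random-cluster measure on the dual graph, with the same $q$ and with edge-weights given by $p_ep_e^\star=q(1-p_e)(1-p_e^\star)$. In terms of
\begin{equation}\label{eq:x}
x_e:=\frac{p_e}{\sqrt q\,(1-p_e)},
\end{equation}
duality reads $x_e^\star=1/x_e$, and $p_e<p_{sd}$ is equivalent to $x_e<1$.

\paragraph{Infinite-volume measures.}
Call $\xi$ \emph{planar} if its blocks can be connected by disjoint trees drawn in the unbounded face of $\Lambda_n$. Any boundary condition induced by a configuration outside $\Lambda_n$ is planar, whether or not infinite clusters are regarded as joined at infinity. An \emph{infinite-volume measure} is a probability measure on configurations of $\Z^2$ whose restriction to each $\Lambda_n$ is a convex combination of measures $\phi_n^\xi$ with $\xi$ planar. Every Gibbs (DLR) measure has this property. So does every subsequential limit of measures on growing domains whose boundary conditions are induced by outside configurations. In particular, infinite-volume measures exist, by compactness.

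\paragraph{Corners and loops.}
Let $\Lambda$ be a finite set of vertices. An edge of the lattice is \emph{inner} if both its endpoints are in $\Lambda$, and \emph{outer} if exactly one is. We work with free boundary conditions: outer edges are always closed, and we set $x_e=0$ for them.

A \emph{corner} is a pair $c=(v,e)$, where $v\in\Lambda$ and $e=e(c)$ is an inner or outer edge at $v$. We picture it as the angular sector at $v$ that precedes $e$ in counter-clockwise order, and we write $c^+$ for the next corner around $v$. We say that $c$ \emph{enters} $e$ and that $c^+$ \emph{leaves} $e$. The set of corners is denoted by $\C$. Each corner enters one edge and leaves one edge.

A configuration $\omega$ defines a permutation of $\C$. If $e(c)$ is closed, then $c\mapsto c^+$. If $c$ and $d$ enter the same open edge, then $c\mapsto d^+$ and $d\mapsto c^+$. The cycles of this permutation are the usual \emph{loops} on the medial lattice, oriented with the primal clusters on their left.

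Set $\sigma(\ell)=1$ if the loop $\ell$ runs counter-clockwise, and $\sigma(\ell)=-1$ otherwise. Loops of the first kind are the exterior boundaries of the $k(\omega)$ clusters. Loops of the second kind correspond to the bounded faces of $\omega$, of which there are $k(\omega)+|\omega|-|\Lambda|$. Therefore
\begin{equation}\label{eq:euler}
\sum_\ell\sigma(\ell)=|\Lambda|-|\omega|
\qquad\text{and}\qquad
\phi_\Lambda(\omega)\propto\sqrt q^{\;\#\text{loops}}\prod_{e\in\omega}x_e .
\end{equation}
A loop turns left by $\alpha_e:=\pi/2$ at a closed edge $e$, and right by $\pi-\alpha_e$ at an open one. Since it can be drawn as a simple closed curve,
\begin{equation}\label{eq:turning}
2\pi\sigma(\ell)=\sum_{c\in\ell}\big(\alpha_{e(c)}-\pi\,1_{\{e(c)\in\omega\}}\big).
\end{equation}
We keep the notation $\alpha_e$ because other angles will appear in Section~\ref{sec:isoradial}.

\section{A circle theorem and a zero-free interval}\label{sec:circle}

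In this section the weights $x_e\geq0$ of the inner edges are arbitrary, and $\lambda\in(0,\pi/2]$. For $\theta\in\mathbb C^\C$, write $\theta(\ell)=\sum_{c\in\ell}\theta_c$ and define
\begin{equation}\label{eq:Z}
Z(\theta):=\sum_\omega\ \prod_{e\in\omega}x_e\ \prod_{\ell}2\cos\big(\theta(\ell)-\lambda\sigma(\ell)\big).
\end{equation}
This is an entire function, real for real $\theta$. We use the notation $z_c=\e^{2\ii\theta_c}$ and $\partial_c=\partial/\partial\theta_c$, and $\one$ is the vector with all coordinates equal to $1$.

If $0<q<4$ and $\sqrt q=2\cos\lambda$, then $Z(0)>0$, and \eqref{eq:euler} shows that $Z(\theta)/Z(0)$ is the $\phi_\Lambda$-expectation of $\prod_\ell\big(\cos\theta(\ell)+\sigma(\ell)\tan\lambda\,\sin\theta(\ell)\big)$. Let $\ell_c$ be the loop through $c$. Differentiating, we find for $c\neq d$
\begin{align}
\partial_c\log Z(0)&=\tan\lambda\;\phi_\Lambda[\sigma(\ell_c)],\label{eq:first}\\
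-\partial_c\partial_d\log Z(0)&=\frac{\phi_\Lambda(\ell_c=\ell_d)}{\cos^2\lambda}-\tan^2\lambda\;\mathrm{Cov}\big(\sigma(\ell_c),\sigma(\ell_d)\big).\label{eq:second}
\end{align}

We first express $Z$ through a six-vertex model, following Baxter, Kelland and Wu~\cite{BKW}. Let $r_e>0$ be given for each inner edge, and let $s\in\{\pm1\}^\C$. If $c$ enters an outer edge $e$, set $w_e(s)=1$ when $s_c=s_{c^+}$, and $w_e(s)=0$ otherwise. If $c$ and $d$ enter an inner edge $e$, set
\[
w_e(s)=\begin{cases}
r_e&\text{if }s_c=s_d=s_{c^+}=s_{d^+},\\
1&\text{if }s_c=s_{c^+}\neq s_d=s_{d^+},\\
x_e&\text{if }s_c=s_{d^+}\neq s_d=s_{c^+},\\
0&\text{otherwise.}
\end{cases}
\]
Define
\[ \Xi_r(\theta):=\sum_s\ \prod_ew_e(s)\ \exp\Big(\ii\sum_cs_c\theta_c\Big). \]
Finally, for every inner or outer edge, let
\begin{equation}\label{eq:psi}
\psi_e:=\frac{\lambda\alpha_e}{\pi}-\arg(1+x_e\e^{\ii\lambda}),
\end{equation}
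and let $\psi\in\mathbb R^\C$ be the vector with coordinates $\psi_c=\psi_{e(c)}$.

\begin{lemma}\label{lem:BKW}
For $r_e=|1+x_e\e^{\ii\lambda}|$, we have $Z(\theta)=\Xi_r(\theta-\psi/2)$. In particular, $Z(\psi)=Z(0)$.
\end{lemma}

\begin{proof}
Write each cosine in \eqref{eq:Z} as a sum of two exponentials. This gives a sum over pairs $(\omega,s)$ in which $s$ is constant on every loop. By \eqref{eq:turning}, the weight of such a pair is
\[ \exp\Big(\ii\sum_cs_c\theta_c\Big)\prod_{e\in\omega}x_e\prod_c\exp\Big(-\frac{\ii\lambda s_c}{2\pi}\big(\alpha_{e(c)}-\pi1_{\{e(c)\in\omega\}}\big)\Big). \]
Fix $s$ and sum over the state of each edge separately. Suppose that $c$ and $d$ enter an inner edge $e$. If $s_c\neq s_d$, their phases cancel and we obtain $w_e(s)$. If $s_c=s_d$, all four signs at $e$ must agree, both states of $e$ are allowed, and we obtain
\[ \e^{-\ii s_c\lambda\alpha_e/\pi}(1+x_e\e^{\ii s_c\lambda})=r_e\e^{-\ii s_c\psi_e}. \]
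In both cases the result is $w_e(s)\e^{-\ii(s_c+s_d)\psi_e/2}$. An outer edge entered by $c$ contributes $w_e(s)\e^{-\ii s_c\psi_e/2}$. This proves the formula. Since $w_e(-s)=w_e(s)$, the function $\Xi_r$ is even, which gives the last claim.
\end{proof}

\begin{theorem}\label{thm:circle}
If $\im\theta_c>0$ for all $c$, or $\im\theta_c<0$ for all $c$, then $Z(\theta)\neq0$.
\end{theorem}

The proof starts from $\lambda=\pi/2$, where the weights satisfy the free-fermion condition of Fan and Wu~\cite{FW} and $Z$ is a determinant. It then increases the $r_e$, by an elementary special case of Asano's contraction method~\cite{Asano}.

\begin{proof}
By complex conjugation, it is enough to consider the case where all $|z_c|<1$.

\paragraph{Step 1: the case $\lambda=\pi/2$.}
Here the weight of a loop is $\ii^{\sigma(\ell)}\e^{-\ii\theta(\ell)}(1-\prod_{c\in\ell}z_c)$. Let $D$ be the diagonal matrix with entries $z_c$, and $M_\omega$ the matrix of the permutation defined by $\omega$. By \eqref{eq:euler},
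\[ Z(\theta)=\ii^{|\Lambda|}\,\e^{-\ii\sum_c\theta_c}\sum_\omega\ \prod_{e\in\omega}(-\ii x_e)\ \det(I-DM_\omega). \]
The matrix $M_\omega$ has one block for each edge $e$, with rows indexed by the corners entering $e$ and columns by the corners leaving $e$. The block of an outer edge is $(1)$. The block of an inner edge is the $2\times2$ identity if $e$ is closed, and $J=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ if $e$ is open.

For any matrix $M$ with this block structure, expand
\[ \det(I-DM)=\sum_{S\subset\C}\det M[S,S]\prod_{c\in S}(-z_c). \]
The minor $\det M[S,S]$ vanishes unless $S$ selects as many rows as columns in each block. In that case it is the product of the corresponding minors of the blocks, times a sign depending only on $S$. The sum over $\omega$ can therefore be performed block by block. At an inner edge, it replaces the minors of order $0$, $1$ and $2$ by
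\[ 1-\ii x_e,\qquad\text{the entries of }I-\ii x_eJ,\qquad 1+\ii x_e \]
respectively. These are $1-\ii x_e$ times the minors of $U_e:=(I-\ii x_eJ)/(1-\ii x_e)$, which is a unitary matrix. If $U$ is the unitary matrix with blocks $U_e$ at inner edges and $(1)$ at outer edges, we get
\[ Z(\theta)=\ii^{|\Lambda|}\,\e^{-\ii\sum_c\theta_c}\prod_e(1-\ii x_e)\ \det(I-DU). \]
This is non-zero, since $\|DU\|<1$.

\paragraph{Step 2: increasing $r_e$.}
The function $\e^{\ii\sum_c\theta_c}\,\Xi_r(\theta)$ is a polynomial of degree at most one in each $z_c$. Since $\psi$ is real, Step~1 and Lemma~\ref{lem:BKW} show that it has no zero in the open unit polydisc when $r_e=\sqrt{1+x_e^2}$ for all $e$. For $\lambda\leq\pi/2$ we have $|1+x_e\e^{\ii\lambda}|\geq\sqrt{1+x_e^2}$. It is thus sufficient to show that this property is preserved when one $r_e$ is replaced by $r_e/\rho$, with $\rho\in(0,1)$.

Let $c$ and $d$ enter $e$, fix all variables in the open unit disc, and write the polynomial as $a_0+a_1z_c+a_2z_d+a_3z_cz_d$. The weight $r_e$ is a factor of $a_0$ and $a_3$, and does not appear in $a_1$ and $a_2$. The new value of the polynomial is therefore $f(\rho)/\rho$, where
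\[ f(u):=a_0+a_3z_cz_d+a_1z_c\,u+a_2z_d\,\bar u . \]
For $|u|=1$, the number $f(u)$ is the value of the old polynomial at $(z_cu,z_d\bar u)$. Hence $f$ does not vanish on the unit circle. Shrinking $z_c$ and $z_d$ to $0$ shows that its winding number around $0$ is zero.

Now $f$ is a real-affine map of the plane. If it is invertible, the vanishing of the winding number implies that it has no zero in the unit disc. If it is not invertible, the disc and the circle have the same image. In both cases $f(\rho)\neq0$.
\end{proof}

Next we use the identity $Z(\psi)=Z(0)$. It reflects the invariance of $q$ under $\lambda\mapsto-\lambda$, a symmetry which Ray and Spinka~\cite{RS} exploited for $q>4$. It gives two points where $Z$ is positive for all weights, and zeros cannot move past either of them.

\begin{proposition}\label{prop:onesided}
Let $\lambda<\pi/2$ and assume that $\psi_c>0$ for all $c$. Then $Z(t\one)\neq0$ for $0\leq t<\min_c\psi_c$.
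\end{proposition}

\begin{proof}
Let $\theta,\theta'$ be real vectors at which $Z$ does not vanish, with $\theta_c<\theta'_c$ for all $c$. By Theorem~\ref{thm:circle}, the function $t\mapsto Z(\theta+t(\theta'-\theta))$ has only real zeros. Let $N(\theta,\theta')$ be the number of them in $(0,1)$, with multiplicity.

On the convex set where all $\im\theta_c>0$, the function $\arg Z$ has a continuous determination. It extends continuously to the real points where $Z\neq0$. Apply the argument principle on the circle with diameter $[0,1]$, whose two halves contribute equally by conjugation symmetry. This gives
\begin{equation}\label{eq:arg}
\pi N(\theta,\theta')=\arg Z(\theta)-\arg Z(\theta').
\end{equation}

We claim that $N(0,\psi)=0$. Replace every $x_e$ by $ax_e$, with $a\in[0,1]$. By \eqref{eq:psi}, the vector $\psi$ varies continuously with $a$ and its coordinates remain positive. Moreover $Z(\psi)=Z(0)>0$ for every $a$. Thus $t\mapsto Z(t\psi)$ never vanishes on the circle with diameter $[0,1]$, and $N(0,\psi)$ does not depend on $a$. For $a=0$ each loop surrounds a single vertex. The angles $\alpha_e$ at a vertex add up to $2\pi$, so that
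\[ Z(t\psi)=\big(2\cos((2t-1)\lambda)\big)^{|\Lambda|}>0\qquad\text{for }t\in[0,1]. \]
This proves the claim.

Let $0<t<\min_c\psi_c$ be such that $Z(t\one)\neq0$. By \eqref{eq:arg}, $N(0,t\one)+N(t\one,\psi)=N(0,\psi)=0$, and hence $N(0,t\one)=0$. The zeros of $t\mapsto Z(t\one)$ are isolated, so $t$ can be taken arbitrarily close to $\min_c\psi_c$.
\end{proof}

\section{A uniform gap below the self-dual point}\label{sec:gap}

Fix $0<q<4$ and $p<p_{sd}$. Let $\lambda\in(0,\pi/2)$ satisfy $\sqrt q=2\cos\lambda$, and let $x<1$ be given by \eqref{eq:x}. Then $\psi_e=\lambda/2$ on outer edges, and
\[ \psi_e=\lambda/2-\arg(1+x\e^{\ii\lambda})>0 \]
on inner edges. This is the only way in which the assumption $p<p_{sd}$ enters. Fix $\delta>0$ smaller than both values, and write $Z_n$ for the function \eqref{eq:Z} on $\Lambda_n$. Our goal is the following.

\begin{theorem}\label{thm:gap}
There exist $\ep>0$ and $n_0$ such that $Z_n(t\one)\neq0$ for all $n\geq n_0$ and all complex $t$ with $|t|\leq\ep$.
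\end{theorem}

By Lemma~\ref{lem:BKW}, $Z_n(\theta)$ is a non-zero constant times $\e^{-\ii\sum_c\theta_c}P_n(z)$, where
\begin{equation}\label{eq:P}
P_n(z):=\sum_{S\subset\C}\ \prod_e\frac{w_e(s^S)}{w_e(s^\emptyset)}\ \prod_{c\in S}\e^{-\ii\psi_c}z_c
\end{equation}
and $s^S$ equals $+1$ exactly on $S$. We have $P_n(0)=1$, and the one-variable polynomial $z\mapsto P_n(z\one)$ has degree $|\C|\leq36n^2$. By Theorem~\ref{thm:circle} and Proposition~\ref{prop:onesided}, its roots can be written $\e^{2\ii\tau_j}$ with $\tau_j\in(\delta,\pi)$. We must show that the $\tau_j$ stay away from $\pi$. Set
\[ y(\tau):=\sin\tau\,\sin(\tau-\delta/2), \]
which belongs to $(0,1]$ for $\tau\in(\delta,\pi)$. Let $\mathcal N_n$ be the counting measure of the points $y(\tau_j)$, with multiplicity.

We will split $\mathcal N_n$ into measures whose moments are local. Locality of the moments of roots is a familiar feature of graph polynomials, see for instance~\cite{CF}. Call two corners \emph{neighbors} if there is an edge which each of them enters or leaves. Their vertices are then equal or adjacent.

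\begin{lemma}\label{lem:local}
Consider a monomial in the Taylor series of $\log P_n$ at $0$, and let $S$ be the set of corners appearing in it. Its coefficient vanishes unless $S$ is connected. Moreover, the coefficient depends on $\Lambda_n$ only through the status (inner or outer) of the edges entered or left by the corners of $S$.
\end{lemma}

\begin{proof}
The coefficient is unchanged if the variables outside $S$ are set to zero. By \eqref{eq:P}, the resulting polynomial depends only on the stated data, and it is a product over the connected components of $S$. Its logarithm is then a sum over these components.
\end{proof}

Let $c$ be a corner of $\Lambda_n$ at the vertex $v$, and $c'$ a corner of $\Lambda_{n'}$ at the vertex $v'$. We say that $(n,c)$ and $(n',c')$ are \emph{$k$-equivalent} if a translation maps $c$ to $c'$ and maps $\Lambda_n\cap(v+\Lambda_k)$ onto $\Lambda_{n'}\cap(v'+\Lambda_k)$.

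\begin{lemma}\label{lem:measures}
There are a constant $B\geq1$ and probability measures $\nu_{n,c}$ on $(0,1]$, indexed by $n\geq1$ and the corners $c$ of $\Lambda_n$, such that:
\begin{itemize}
\item[\rm(i)] $\sum_c\nu_{n,c}=\mathcal N_n$;
\item[\rm(ii)] $\int y^{-1}\dd\nu_{n,c}(y)\leq B$;
\item[\rm(iii)] if $(n,c)$ and $(n',c')$ are $k$-equivalent, then $\nu_{n,c}$ and $\nu_{n',c'}$ have the same moments up to order $k$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $P_n=P^{(0)}+z_cP^{(1)}$, where $P^{(0)}$ and $P^{(1)}$ do not involve $z_c$. By Theorem~\ref{thm:circle}, we have $P^{(0)}\neq0$ and $|P^{(1)}|\leq|P^{(0)}|$ in the open unit polydisc. With $f=-z_cP^{(1)}/P^{(0)}$, this gives
\begin{equation}\label{eq:herglotz}
\ii\,\partial_c\log Z_n=1-2z_c\frac{\partial\log P_n}{\partial z_c}=\frac{1+f}{1-f},\qquad |f|\leq|z_c|.
\end{equation}
Take $\theta=t\one$. As a function of $z=\e^{2\ii t}$, the expression \eqref{eq:herglotz} is holomorphic in the unit disc, has positive real part, and equals $1$ at $0$. By the Herglotz representation theorem, there is a unique probability measure $\mu_c$ on $[0,\pi)$ such that
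\begin{equation}\label{eq:mu}
\ii\,\partial_c\log Z_n(t\one)=\int\frac{\e^{2\ii\tau}+z}{\e^{2\ii\tau}-z}\dd\mu_c(\tau)=\ii\int\cot(t-\tau)\dd\mu_c(\tau).
\end{equation}
The sum of \eqref{eq:herglotz} over $c$ equals $\sum_j(\e^{2\ii\tau_j}+z)/(\e^{2\ii\tau_j}-z)$. By uniqueness, $\sum_c\mu_c$ is the counting measure of the $\tau_j$. In particular each $\mu_c$ is carried by the $\tau_j$, and \eqref{eq:mu} extends to $t=0$. Let $\nu_{n,c}$ be the image of $\mu_c$ under $y$. Then (i) holds.

For $\tau\in(\delta,\pi)$ we have
\[ \frac{\sin(\delta/2)}{y(\tau)}=\cot(\tau-\delta/2)-\cot\tau\leq\cot(\delta/2)+\cot(-\tau). \]
By \eqref{eq:mu} and \eqref{eq:first}, $\int\cot(-\tau)\dd\mu_c=\partial_c\log Z_n(0)\leq\tan\lambda$. This proves (ii), with $B=(\cot(\delta/2)+\tan\lambda)/\sin(\delta/2)$.

For $j\geq1$, the coefficient of $z^j$ in \eqref{eq:mu} is $2\int\e^{-2\ii j\tau}\dd\mu_c$. By \eqref{eq:herglotz}, it is determined by the monomials of degree $j$ in $\log P_n$ that contain $z_c$. By Lemma~\ref{lem:local}, it is the same for $j$-equivalent pairs. Since $y(\tau)$ is a linear combination of $1$ and $\e^{\pm2\ii\tau}$, we obtain (iii).
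\end{proof}

The rest of the proof uses only (i)--(iii) and the fact that $\mathcal N_n$ takes integer values. For an integer $m\geq1$, define $S_m$ by
\[ S_m(\sin^2\beta)=\Big(\frac{\sin m\beta}{m\sin\beta}\Big)^4 . \]
This is a polynomial of degree $2m-2$, and
\begin{equation}\label{eq:S}
0\leq S_m(y)\leq\min\{1,(m^2y)^{-2}\}\ \text{ on }[0,1],\qquad S_m(y)\geq\tfrac17\ \text{ on }[0,m^{-2}].
\end{equation}
For the last bound, note that if $\beta\in[0,\pi/2]$ and $\sin\beta\leq1/m$, then $m\beta\leq\pi/2$. Hence $\sin m\beta\geq\frac2\pi m\sin\beta$, and $(2/\pi)^4>1/7$.

\begin{lemma}\label{lem:start}
For every $K\geq1$, we have $\mathcal N_n\big((0,K^2/n^2]\big)=0$ for all large $n$.
\end{lemma}

\begin{proof}
Let $c$ be one of the four corners at the origin. By (iii), the $k$-th moment of $\nu_{n,c}$ is the same for all $n\geq k$. Hence $\nu_{n,c}$ converges weakly to a measure $\nu_{\infty,c}$ on $[0,1]$ with these moments. By (ii) and lower semi-continuity, $\int y^{-1}\dd\nu_{\infty,c}\leq B$; in particular there is no atom at $0$. By \eqref{eq:S}, the function $m^2yS_m(y)$ is bounded by $1$, and it tends to $0$ for each $y>0$. Dominated convergence gives
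\begin{equation}\label{eq:littleo}
m^2\int S_m\dd\nu_{\infty,c}=\int m^2yS_m(y)\,\frac{{\rm d}\nu_{\infty,c}(y)}{y}\xrightarrow[m\to\infty]{}0 .
\end{equation}

Set $I=(0,K^2/n^2]$ and $m=\lfloor n/(128BK^2)\rfloor$, so that $I\subset[0,m^{-2}]$. Consider a corner $c'$ of $\Lambda_n$ whose vertex is in $\Lambda_{n-2m}$. By (iii), the moments of $\nu_{n,c'}$ up to order $2m$ are those of one of the four measures $\nu_{\infty,c}$. Therefore
\[ \nu_{n,c'}(I)\leq7\int S_m\dd\nu_{n,c'}=7\int S_m\dd\nu_{\infty,c}. \]
There are at most $36n^2$ such corners and $n/m$ is bounded, so by \eqref{eq:littleo} their total contribution to $\mathcal N_n(I)$ tends to $0$.

There are at most $64mn$ other corners. By (ii), each contributes at most $BK^2/n^2$, for a total of at most $1/2$. Thus $\mathcal N_n(I)<1$ for large $n$. Being an integer, it is zero.
\end{proof}

The next lemma is the finite-size criterion. It relies on the fact that polynomials of degree $n$ resolve distances of order $n^{-2}$ at the end of an interval. The same property of Chebyshev polynomials underlies decay estimates for inverses of positive band matrices~\cite{DMS}.

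\begin{lemma}\label{lem:step}
There exists $K_0\geq20$ with the following property. If $K_0/n\leq g\leq1/2$ and $\mathcal N_n\big((0,g^2]\big)=0$, then $\mathcal N_{n'}\big((0,(g-1/n)^2]\big)=0$ whenever $n\leq n'\leq2n$.
\end{lemma}

\begin{proof}
For every corner $c'$ of $\Lambda_{n'}$, there is a corner $c$ of $\Lambda_n$ such that $(n,c)$ and $(n',c')$ are $n$-equivalent. To find it, move each coordinate of the vertex of $c'$ towards $0$ by $n'-n$, stopping at $0$ if it is reached.

Let $m=\lfloor1/g\rfloor\geq1/(2g)$ and $k=\lfloor n/4\rfloor\geq n/5$. Let $T_k$ be the Chebyshev polynomial of degree $k$, and set
\[ Q(y):=S_m(y)\;T_k\Big(1+\frac{2(g^2-y)}{1-g^2}\Big)^2 . \]
This polynomial is non-negative on $[0,1]$, and its degree is at most $2m+2k\leq n$.

On $[g^2,1]$, which carries $\nu_{n,c}$, the argument of $T_k$ lies in $[-1,1]$. There we have $Q\leq S_m\leq1/(m^2y)$. By (iii) and (ii),
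\[ \int Q\dd\nu_{n',c'}=\int Q\dd\nu_{n,c}\leq B/m^2\leq4Bg^2 . \]
On $I:=(0,(g-1/n)^2]$, we have $S_m\geq1/7$ and the argument of $T_k$ is at least $1+2g/n$. Recall that $T_k(1+a)\geq\frac12(1+\sqrt{2a})^k$ for $a\geq0$, and that $1+2u\geq\e^u$ for $u\in[0,1]$. It follows that $Q\geq\frac1{28}\exp\big(\frac25\sqrt{gn}\big)$ on $I$. Summing over the at most $144n^2$ corners of $\Lambda_{n'}$, we find
\[ \mathcal N_{n'}(I)\leq144\cdot28\cdot4B\,(gn)^2\exp\big(-\tfrac25\sqrt{gn}\big). \]
Choose $K_0$ so that the right-hand side is less than $1$ whenever $gn\geq K_0$. The integer $\mathcal N_{n'}(I)$ is then zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
By Lemma~\ref{lem:start}, we can choose $n_0$ such that $g_0:=(K_0+2)/n_0\leq1/2$ and $\mathcal N_{n_0}((0,g_0^2])=0$. Set $n_j=2^jn_0$ and $g_{j+1}=g_j-1/n_j$. Then $g_j\geq K_0/n_0\geq K_0/n_j$ for all $j$, so Lemma~\ref{lem:step} can be applied repeatedly. With $\ep_0=(K_0/n_0)^2$, we obtain $\mathcal N_n((0,\ep_0])=0$ for all $n\geq n_0$.

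Since $y(\tau)\leq\pi-\tau$, no $\tau_j$ lies in $[\pi-\ep_0,\pi)$. The zeros of $t\mapsto Z_n(t\one)$ are the points of $\tau_j+\pi\Z$, so the theorem holds with $\ep=\min(\ep_0,\delta)$.
\end{proof}

\section{Exponential decay and the proofs of Theorems~\ref{thm:critical} and~\ref{thm:decay}}\label{sec:proofs}

We first turn the gap into an estimate for the free measure. That a zero-free region of Lee--Yang type implies decay of correlations goes back to Penrose and Lebowitz~\cite{PL}. Here the relevant correlation is \eqref{eq:second}, which is a difference of two terms. The second term disappears when one of the corners is on the boundary.

\begin{proposition}\label{prop:free}
Let $0<q<4$ and $p<p_{sd}$. There exist $C_1,c_1\in(0,\infty)$ such that $\phi_n^0(0\lra b)\leq C_1\e^{-c_1n}$ for all $n\geq1$ and $b\in\partial\Lambda_n$.
\end{proposition}

\begin{proof}
We may assume that $n\geq n_0$. Let $d=(b,e)$, where $e$ is an outer edge at $b$. The loop $\ell_d$ crosses $e$, so it borders the unbounded face of $\omega$. It is therefore the exterior boundary of the cluster of $b$, and $\sigma(\ell_d)=1$ in every configuration. Let $c\neq d$ be a corner whose vertex is at graph distance $L$ from $b$, and set
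\[ H(t):=-\partial_c\partial_d\log Z_n(t\one). \]
By \eqref{eq:second}, $\phi_n^0(\ell_c=\ell_d)=H(0)\cos^2\lambda$.

By \eqref{eq:herglotz}, $|\partial_c\log Z_n(\theta)|\leq\coth(\im\theta_c)$ when all coordinates of $\theta$ have positive imaginary part. Cauchy's estimate in the variable $\theta_d$ gives $|H(t)|\leq h^{-1}\coth h$ when $\im t=h>0$.

Moreover, $H$ is a holomorphic function of $z=\e^{2\ii t}$ in the unit disc, and by Lemma~\ref{lem:local} it vanishes to order at least $L$ at $z=0$. Apply the maximum principle to $H/z^L$ on the disc $|z|\leq\e^{-h}$, whose boundary corresponds to $\im t=h/2$. At $|z|=\e^{-2h}$ we obtain
\[ |H(t)|\leq\frac2h\coth\Big(\frac h2\Big)\,\e^{-Lh}\qquad\text{for }|\im t|=h>0, \]
the case $\im t<0$ following by conjugation.

By Theorem~\ref{thm:gap}, $H$ is holomorphic in a neighborhood of the disc $|t|\leq\ep$. Hence $\log|H(0)|$ is at most the average of $\log|H|$ over the circle $|t|=\ep$. The logarithm of the prefactor $\frac2h\coth\frac h2$ is integrable on this circle, and the average of $h$ is $2\ep/\pi$. Thus
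\begin{equation}\label{eq:loopdecay}
\phi_n^0(\ell_c=\ell_d)\leq C(\ep)\,\e^{-2\ep L/\pi}.
\end{equation}

If $0\lra b$, then $\ell_d$ surrounds the origin, so it contains a corner whose vertex is at distance at least $n$ from $b$. It remains to sum \eqref{eq:loopdecay} over the at most $36n^2$ such corners.
\end{proof}

\begin{remark}
For $q=1$ boundary conditions are irrelevant. Proposition~\ref{prop:free} and duality then give a proof that $p_c=1/2$ for bond percolation, without crossing estimates or differential inequalities.
\end{remark}

We now compare boundary conditions, and this is where $q<1$ is needed. The hitting representation in the next lemma comes from~\cite{OpenAI}. It rests on a polymer expansion with negative activities, which also appears in~\cite{Tree}. The sign of the activities is a case of a result in~\cite{JS}, and the second step of the proof is a standard argument for repulsive gases~\cite{SS}.

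\begin{lemma}\label{lem:hitting}
Let $0<q<1$, let $G=(V,E)$ be a finite graph with edge-weights $p_e\in(0,1)$, and let $o\in V$. There is a random subset $\Y$ of $V$ such that
\[ \phi_G^A(o\lra A)=\mathbb P(\Y\cap A\neq\emptyset)\qquad\text{for every }A\subset V. \]
\end{lemma}

\begin{proof}
We may remove the self-loops of $G$. For $W\subset V$, let $F(W)>0$ be the expectation, under Bernoulli percolation with parameters $p_e$, of $q$ raised to the number of clusters contained in $W$. If $W=V\setminus A$, then
\begin{equation}\label{eq:ratio}
\frac{F(W\setminus\{o\})}{F(W)}=1+(q^{-1}-1)\,\phi_G^A(o\not\lra A).
\end{equation}

\paragraph{Step 1: a polymer expansion.}
Set $\kappa=1-q$, $a_e=p_e/(1-p_e)^2$ and $b_e=p_e/(1-p_e)$. Write $q=1-\kappa$ for each cluster contained in $W$ and expand the product. Let $X$ be the union of the clusters for which $-\kappa$ is chosen, and $E(X)$ the set of edges with both endpoints in $X$. We get
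\[ F(W)=\sum_{X\subset W}\Big(\prod_{v\in X}\prod_{e\ni v}(1-p_e)\Big)\sum_{\omega\subset E(X)}(-\kappa)^{k(X,\omega)}\prod_{e\in\omega}a_e\prod_{e\in E(X)\setminus\omega}(1+b_e), \]
where $k(X,\omega)$ counts the components of the graph $(X,\omega)$. After expanding the last product, the inner sum becomes $\sum_{E'\subset E(X)}T(X,E')$, with
\[ T(X,E'):=\sum_{\omega\subset E'}(-\kappa)^{k(X,\omega)}\prod_{e\in\omega}a_e\prod_{e\in E'\setminus\omega}b_e . \]
The function $T$ is multiplicative over connected components.

It is also negative on every connected multigraph $\Gamma$, by induction on the number of edges. A single vertex gives $-\kappa$, and a self-loop contributes a factor $a_e+b_e$. If $e$ is a bridge, then $T(\Gamma)=(a_e-\kappa b_e)T(\Gamma/e)$, and $a_e>\kappa b_e$. For any other edge, $T(\Gamma)=a_eT(\Gamma/e)+b_eT(\Gamma\setminus e)$, and both graphs are connected.

Grouping terms according to the vertex sets of the components of $(X,E')$, we find numbers $\gamma(X)\geq0$, independent of $W$, such that $F(W)$ is the sum of $\prod_j(-\gamma(X_j))$ over all families of disjoint non-empty subsets $X_j$ of $W$. In particular,
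\begin{equation}\label{eq:recursion}
F(W)=F(W\setminus\{v\})-\sum_{X:\ v\in X\subset W}\gamma(X)F(W\setminus X).
\end{equation}

\paragraph{Step 2: positivity.}
Let $\mathcal K$ be the cone of functions of the form $W\mapsto\sum_{X\subset W}m(X)$ with $m\geq0$. It is closed under sums, products and limits. For $D\subset V$ and $v\notin D$, set
\[ R_{v,D}(W):=\frac{F(W\setminus(D\cup\{v\}))}{F(W\setminus D)} . \]
We show that $R_{v,D}-1\in\mathcal K$, by downward induction on $|D|$. By \eqref{eq:recursion},
\[ h(W):=1-\frac1{R_{v,D}(W)}=\sum_{X:\ v\in X\subset V\setminus D}\gamma(X)\,1_{\{X\subset W\}}\,\frac{F(W\setminus(D\cup X))}{F(W\setminus(D\cup\{v\}))}. \]
The last ratio is a telescoping product, possibly empty, of functions $R_{v',D'}$ with $|D'|>|D|$. Hence $h\in\mathcal K$. Since $F>0$, we have $0\leq h<1$, and so $R_{v,D}-1=\sum_{j\geq1}h^j$ belongs to $\mathcal K$.

Taking $v=o$ and $D=\emptyset$, we deduce from \eqref{eq:ratio} that $\phi_G^A(o\not\lra A)=\sum_{X\cap A=\emptyset}m(X)$ for some $m\geq0$. The case $A=\emptyset$ shows that $m$ is a probability distribution. Let $\Y$ have law $m$.
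\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
Taking $A=\{b\}$ in Lemma~\ref{lem:hitting} gives $\phi_G(o\lra b)=\mathbb P(b\in\Y)$. Apply the lemma first to the graph $\Lambda_n/\xi$, with $o=0$. For every $b\in\partial\Lambda_n$,
\[ \phi_n^\xi(0\lra b)=\mathbb P(b\in\Y)\leq\mathbb P(\Y\cap\partial\Lambda_n\neq\emptyset)=\phi_n^1(0\lra\partial\Lambda_n). \]
Now apply it to the graph $\Lambda_n$. A union bound gives
\[ \phi_n^1(0\lra\partial\Lambda_n)\leq\sum_{b\in\partial\Lambda_n}\phi_n^0(0\lra b). \]
With Proposition~\ref{prop:free}, these inequalities yield $\phi_n^\xi(0\lra\partial\Lambda_n)\leq(8n)^2C_1\e^{-c_1n}$, which proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
We treat the two sides of the self-dual point in turn.

\paragraph{The case $p<p_{sd}$.}
By Theorem~\ref{thm:decay}, applied around each vertex, no infinite-volume measure has an infinite cluster.

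To prove uniqueness, fix a configuration $\eta$ on a finite set of edges, and another edge $e=uv$. Let $n$ be large and $A=\partial\Lambda_n$. Conditionally on $\eta$, the measure $\phi_n^\xi$ is the random-cluster measure on a graph $G$ obtained from $\Lambda_n/\xi$ by contractions and deletions. Lemma~\ref{lem:hitting} with $o=u$ gives
\[ 0\leq\phi_G^{A\cup\{v\}}(u\lra A\cup\{v\})-\phi_G(u\lra v)\leq\phi_G^A(u\lra A)=\phi_n^1(u\lra\partial\Lambda_n\,|\,\eta). \]
The first probability does not depend on $\xi$. The last one tends to $0$, by Theorem~\ref{thm:decay} and finite energy. In view of \eqref{eq:edge}, the oscillation over $\xi$ of $\phi_n^\xi(e\text{ is open}\,|\,\eta)$ tends to $0$.

By the chain rule, the same holds for the probability of any event depending on finitely many edges. The maximum over $\xi$ of such a probability is non-increasing in $n$ and the minimum is non-decreasing, by the domain Markov property. Hence the measures $\phi_n^\xi$ converge, uniformly in $\xi$, to a limit $\phi_{p,q}$. Any measure whose restriction to each $\Lambda_n$ is a convex combination of the $\phi_n^\xi$ must equal $\phi_{p,q}$.

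\paragraph{The case $p>p_{sd}$.}
Let $\phi$ be an infinite-volume measure, and $\phi^\star$ the law of the dual configuration. If $\xi$ is planar, $\Lambda_n/\xi$ is a plane graph whose dual agrees with the dual lattice away from the boundary. By planar duality and the domain Markov property, the restriction of $\phi^\star$ to any dual box is a convex combination of random-cluster measures with edge-weight $p^\star<p_{sd}$. By the first case, $\phi^\star=\phi_{p^\star,q}$. Thus $\phi$ is unique, and all dual clusters are finite.

A dual circuit surrounding $\Lambda_N$ contains a dual vertex $f$ with $|f|\geq N$, and its diameter is at least $|f|$. By Theorem~\ref{thm:decay}, the probability that some such circuit is open is at most $\sum_{|f|\geq N}C'\e^{-c'|f|}$, which tends to $0$ as $N\to\infty$. In the absence of such a circuit, $\Lambda_N$ meets an infinite cluster. Hence an infinite cluster exists almost surely. It is unique, because two distinct infinite clusters would be separated by an infinite dual path.
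\end{proof}

\section{Triangular, hexagonal and other isoradial lattices}\label{sec:isoradial}

A plane graph is \emph{isoradial} if each face is inscribed in a circle of radius one whose center is interior to the face. Each edge $e$ is then a diagonal of a rhombus, whose other two vertices are the centers of the adjacent faces. Let $\alpha_e\in(0,\pi)$ be the angle of this rhombus at the endpoints of $e$. With $\sqrt q=2\cos\lambda$, set
\[ x_{\rm cr}(\alpha):=\frac{\sin(\lambda\alpha/\pi)}{\sin(\lambda(\pi-\alpha)/\pi)} . \]
These are the usual isoradial weights, which are known to be critical when $q\geq1$~\cite{DLM}.

Consider an isoradial graph with edge-weights $p_e\in(0,1)$, and assume that both are invariant under a rank-two lattice of translations. Choose affine coordinates in which this lattice is $\Z^2$ and the origin is a vertex. Let $\Lambda_n$ be the set of vertices in $[-n,n+1)^2$, and $\partial\Lambda_n$ the set of those incident to an outer edge. Boundary conditions and infinite-volume measures are defined as in Section~\ref{sec:basic}, and $x_e$ is given by \eqref{eq:x}.

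\begin{theorem}\label{thm:isoradial}
Let $0<q<1$. If $x_e<x_{\rm cr}(\alpha_e)$ for every $e$, then the estimate of Theorem~\ref{thm:decay} holds, and there is a unique infinite-volume measure, which has no infinite cluster. If $x_e>x_{\rm cr}(\alpha_e)$ for every $e$, then there is a unique infinite-volume measure, and it has exactly one infinite cluster almost surely.
\end{theorem}

\begin{proof}
We go through the places where the geometry of $\Z^2$ was used. Assume first that $x_e<x_{\rm cr}(\alpha_e)$ for every $e$.

\paragraph{The zero-free interval.}
Corners correspond to sides of rhombi. Draw the loops as disjoint smooth curves that cross these sides orthogonally at their midpoints. In the rhombus of $e$, a loop turns by $\alpha_e$ if $e$ is closed and by $\alpha_e-\pi$ if $e$ is open. Hence \eqref{eq:turning} holds. The angles $\alpha_e$ at a vertex add up to $2\pi$, and \eqref{eq:euler} holds for any plane graph, so Section~\ref{sec:circle} applies as written.

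By the law of sines, $\arg(1+x\e^{\ii\lambda})=\lambda\alpha/\pi$ exactly when $x=x_{\rm cr}(\alpha)$, and this argument increases with $x$. Our assumption therefore says that $\psi_e>0$ on inner edges. On outer edges, $\psi_e=\lambda\alpha_e/\pi>0$. By periodicity, we can choose $\delta>0$ smaller than all these values, independently of $n$.

\paragraph{The gap.}
The \emph{cell} of a vertex is the integer part of its coordinates. Let $R\geq1$ be an integer bounding the $\ell^\infty$-distance between the cells of adjacent vertices. Define $k$-equivalence using translations in $\Z^2$, with $v+\Lambda_k$ replaced by the set of vertices whose cell is within distance $Rk$ of that of $v$. Lemmas~\ref{lem:local} and~\ref{lem:measures} are then unchanged.

In Lemma~\ref{lem:start}, the four corners at the origin are replaced by the finitely many corners of one cell, and $\Lambda_{n-2m}$ by $\Lambda_{n-2Rm}$. There are $O(n^2)$ corners in all and $O(mn)$ outside $\Lambda_{n-2Rm}$, so it suffices to replace $128$ by a constant depending on the graph. In Lemma~\ref{lem:step}, the same displacement, applied to cells, gives $\lfloor n/R\rfloor$-equivalent pairs. We take $k=\lfloor n/(4R)\rfloor$ and $K_0\geq20R$, so that $Q$ has degree at most $n/R$. The final bound becomes a constant times $(gn)^2\exp(-\frac2{5R}\sqrt{gn})$, which is again less than $1$ for $K_0$ large. Theorem~\ref{thm:gap} follows.

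\paragraph{Exponential decay.}
In Proposition~\ref{prop:free} we used that outer edges lie in the unbounded face of $\Lambda_n$. Consecutive edges $e,e'$ at a vertex make an angle $(\alpha_e+\alpha_{e'})/2<\pi$. Hence, for any non-zero linear form, every vertex has a neighbor at which the form is strictly larger. It follows that any vertex outside $\Lambda_n$ is joined to infinity by a path avoiding $\Lambda_n$, which is what we need.

Moreover, a loop that passes through a corner at $b\in\partial\Lambda_n$ and surrounds the origin reaches a graph distance from $b$ at least proportional to $n$. Proposition~\ref{prop:free} therefore holds. Lemma~\ref{lem:hitting} was proved for arbitrary graphs and weights, so Theorem~\ref{thm:decay} and the sub-critical part of Theorem~\ref{thm:critical} follow as before. The constants can be taken independent of the vertex chosen as origin, since there are finitely many vertices up to translation.

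\paragraph{The super-critical case.}
The dual graph is doubly periodic and isoradial, with angles $\pi-\alpha_e$ and weights $1/x_e$. Since $x_{\rm cr}(\pi-\alpha)=1/x_{\rm cr}(\alpha)$, the assumption $x_e>x_{\rm cr}(\alpha_e)$ puts the dual model in the case just treated. The super-critical part of the proof of Theorem~\ref{thm:critical} then applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:triangular}]
The triangular lattice is isoradial with $\alpha_e=\pi/3$, and $x_{\rm cr}(\pi/3)=1/(2\cos(\lambda/3))$. By Theorem~\ref{thm:isoradial}, the transition occurs when $p/(1-p)$ equals
\[ y_c=\frac{\cos\lambda}{\cos(\lambda/3)}=4\cos^2(\lambda/3)-3, \]
which satisfies $y_c^2(y_c+3)=4\cos^2\lambda=q$. The hexagonal lattice is the dual graph, and replacing $y$ by $q/y$ turns this equation into $y^3-3qy=q^2$.
\end{proof}

\end{document}
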